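# Cantor–Łukasiewicz set theory is inconsistent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We refute Skolem's conjecture that unrestricted comprehension is consistent in infinite-valued Łukasiewicz logic. The contradiction needs no extensionality, induction, abstraction terms or infinitary rules. More generally, comprehension has only trivial models over every linearly ordered residuated lattice. It is therefore inconsistent in MTL and trivial in Abelian logic. Over [0,1] we find the exact threshold: the comprehension axioms can all have truth value above 1/2, but not uniformly above 1/2.

## 1. Introduction

The comprehension schema **Comp** consists of the sentences

$$\forall\bar y\,\exists z\,\forall x\,\bigl(x\in z\leftrightarrow\varphi(x,\bar y)\bigr),\qquad z\text{ not free in }\varphi .$$

In Łukasiewicz logic, Russell's sentence can take the value 1/2, so it yields no contradiction. Skolem [16] conjectured in 1957 that the whole schema is consistent in this logic. The theory, usually formulated with abstraction terms $\{x\mid\varphi\}$, is called *Cantor–Łukasiewicz set theory*.

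### Previous results

- Skolem [16] proved consistency for quantifier-free $\varphi$. Chang [2] and Fenstad [7] treated further fragments, without parameters or with restrictions on the positions of variables.
- White [18] published a proof of full consistency in 1979. Terui found a gap in it, which reopened the problem (see [12, 14]).
- The most recent result we know is due to Terui [17] (2026). He proves a restricted fragment consistent and records the full problem as open.
- Grishin [9] proved that Comp is consistent in contraction-free logic, and hence over $\mathrm{FL_{ew}}$. Běhounek and Haniková [1] raised the question for MTL, which is $\mathrm{FL_{ew}}$ with prelinearity and is weaker than Łukasiewicz logic.
- Contradictions were known after adding extensionality [9] or an induction schema for the natural numbers [11].

### New results

A *residuated chain* is a linearly ordered monoid $(A,\le,\cdot,t)$ with operations $\backslash$ and $/$ such that

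$$ab\le c\iff b\le a\backslash c\iff a\le c/b .$$

It need not be commutative or bounded, and it may carry further constants or operations. We write $a\to b$ for $a\backslash b$, and $a\leftrightarrow b$ for $(a\to b)\wedge(b\to a)$.

An $A$-valued structure has a nonempty domain and interprets $\forall,\exists$ as infimum and supremum. It is *safe* if every formula has a value under every assignment. A sentence *holds* if its value is at least $t$. The standard Łukasiewicz chain is $[0,1]$ with $t=1$, $a\cdot b=\max(0,a+b-1)$, $a\to b=\min(1,1-a+b)$ and a constant for $0$.

**Theorem 1.** *If Comp holds in a safe structure over a residuated chain, then every formula has value $t$ under every assignment. In particular, Comp has no model over the standard Łukasiewicz chain.*

Each logic named in the next corollary has a standard finitary predicate calculus. In that calculus, a countable theory proves a sentence exactly when the sentence holds in all its safe models over linearly ordered algebras of the logic. See [10] for Łukasiewicz logic, [6] for MTL, and [4, Chapter 7] in general. Theorem 1 therefore gives:

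**Corollary.** *Comp is inconsistent in first-order MTL and all its extensions, including Łukasiewicz predicate logic. It proves every sentence in the first-order versions of uninorm logic, Abelian logic, pointed Abelian logic and Łukasiewicz unbound logic.*

The axioms $x\in\{x\mid\varphi\}\leftrightarrow\varphi$ imply Comp, so the corollary also covers the formulation with abstraction terms. In particular, the consistency claim of [18] is false.

**Theorem 2.** *In every structure over the standard Łukasiewicz chain, the infimum of the values of the axioms of Comp is at most $1/2$. There is such a structure in which every axiom of Comp has value strictly greater than $1/2$.*

### Method

To cover arbitrary residuated chains, we borrow a device from the approach of Cintula, Jankovec and Noguera [3] to superabelian logics. They reduce to chains by semilinearity, distinguish a point $f<t$, and recover Łukasiewicz logic through the truncation $(p\vee f)\wedge t$, which goes back to [15]. We use as the point any undesignated value taken by a formula. On the interval $[f,t]$, linearity provides connectives that round nearly classical values to classical ones.

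Rounding cannot make every predicate classical. Our main observation is that it does make *isomorphism of suitably presented orders* classical. Being a code of an order remains a matter of degree. However, every code of positive degree is isomorphic to a code of degree 1, so this fuzziness disappears on isomorphism types. We can then run the Burali-Forti argument, in the style of Girard's paradox [5, 8].

The proofs of Theorems 1 and 2 are self-contained, apart from one use of Banach's fixed point theorem.

## 2. Reduction to a theorem on universal predicates

A *gap chain* is a linear order $L$ with least element $0$, greatest element $1\ne0$, and unary operations $\neg,\ell,h$ such that:

- $\neg0=1$ and $\neg1=0$;
- $\ell$ and $h$ fix both $0$ and $1$;
- $\ell(a)>0$ implies $h(a)=1$.

The example to keep in mind is $[0,1]$ with $\neg a=1-a$, $\ell(a)=\max(0,2a-1)$ and $h(a)=\min(1,2a)$.

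A *predicate system* on a nonempty set $M$ is a family of functions $M^n\to L$, for $n\ge0$, whose members are called *definable*. The family must contain the constants $0,1$ and be closed under:

- permuting, identifying and adding variables, and substituting elements of $M$ for variables;
- pointwise application of $\wedge=\min$, $\vee=\max$, $\neg$, $\ell$ and $h$;
- $\forall x=\inf_x$ and $\exists x=\sup_x$, which are required to exist.

The values $0$ and $1$ are called *crisp*. We say that $Q$ *extends* $P$, written $Q\sqsupseteq P$, if $Q(\bar x)=P(\bar x)$ whenever $P(\bar x)$ is crisp. In that case $Q(\bar x)>0$ implies $P(\bar x)>0$. We often write an argument as a subscript, as in $E_z(x)=E(z,x)$.

**Theorem 3.** *No predicate system over a gap chain contains a binary predicate $E$ such that every definable unary predicate is extended by some $E_z$.*

We prove this in Sections 3–5.

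**Proof of Theorem 1 from Theorem 3.** Suppose some formula takes a value $a\ne t$. If $a>t$, then $a\to t<t$. So in either case some formula with parameters has a value $f<t$.

Let $L=[f,t]$, with $f$ and $t$ in the roles of $0$ and $1$. Define

$$\neg a=(a\to f)\wedge t,\qquad \ell(a)=a^2\vee f,\qquad h(a)=(\neg a\to a)\wedge t .$$

For $a\in L$ we have $f\le\neg a\le t$, $a^2\le a$ and $a\le h(a)\le t$. Thus these operations map $L$ into $L$. They take the required values at $f$ and $t$. If $\ell(a)>f$, then $a\not\le a\to f$. By linearity $\neg a<a$, and so $h(a)=t$. Hence $L$ is a gap chain.

The $L$-valued functions given by formulas with parameters form a predicate system. Put $\kappa(a)=(a\vee f)\wedge t$ and

$$E_z(x)=\bigl(h(\kappa(x\in z))\bigr)^3\vee f .$$

This predicate is definable. We show that every definable $P:M\to L$ is extended by some $E_z$, which contradicts Theorem 3.

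Let $\delta_z=t\wedge\forall x\,(x\in z\leftrightarrow P(x))$. By Comp and linearity, $\sup_z\delta_z=t$. Suppose $\delta_z^3\le f$ for all $z$. Then linearity gives $\delta_{z_1}\delta_{z_2}\delta_{z_3}\le f$ for all $z_1,z_2,z_3$. Residuated multiplication preserves existing suprema in each argument, so $t\le f$, which is false.

We may therefore fix $z$ such that $\delta=\delta_z$ satisfies $\delta^3>f$. Given $x$, let $\varepsilon$ be the value of $x\in z$ and let $a=\kappa(\varepsilon)$.

If $P(x)=t$, then $\delta\le\varepsilon$, so $\delta\le a$. Hence $a^2\ge\delta^2\ge\delta^3>f$. It follows that $h(a)=t$ and $E_z(x)=t$.

If $P(x)=f$, then $\varepsilon\delta\le f$. Since $a\le\varepsilon\vee f$ and $\delta\le t$, we get $a\delta\le f$, and so $\delta\le\neg a$. Therefore

$$\delta\cdot h(a)\cdot\delta\le\neg a\cdot(\neg a\to a)\cdot\delta\le a\delta\le f .$$

As $\delta^3>f$, this forces $h(a)<\delta$. Then $h(a)^3\le\delta\cdot h(a)\cdot\delta\le f$, so $E_z(x)=f$. ∎

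### Conventions for Sections 3–5

Assume, for a contradiction, that a predicate $E$ as in Theorem 3 exists. Define

$$m=\ell\circ h,\qquad u=h\circ h,\qquad c(a)=\ell(a)\vee\neg u(a).$$

The operations $\ell,m,u$ fix $0$ and $1$. The gap condition gives

$$\ell(a)>0\Rightarrow m(a)=1,\qquad m(a)>0\Rightarrow u(a)=1,\qquad \neg u(a)>0\Rightarrow m(a)=0. \tag{1}$$

Consequently,

$$c(0)=c(1)=1,\qquad c(a)>0\Rightarrow m(a)\text{ is crisp}. \tag{2}$$

We write $mP$ for $m\circ P$, and similarly for the other operations. We abbreviate $\neg a\vee b$ by $a\supset b$, and $(a\supset b)\wedge(b\supset a)$ by $a\rightleftharpoons b$. On crisp values these are the classical connectives.

A positive supremum has a positive term, and all terms of a positive infimum are positive. We use both facts freely. We never assume that a supremum or infimum is attained.

## 3. Coding relations

Say that $P$ *separates* $x$ from $y$ if $P(x)=1$ and $P(y)=0$. Write $x\equiv y$ if no definable predicate separates $x$ from $y$. The next lemma is a variant of the known crispness of Leibniz equality in Cantor–Łukasiewicz set theory [11].

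**Lemma 4.** *The relation $\equiv$ is an equivalence relation, and its characteristic function $e$ is definable. If $R$ is definable, $x\equiv x'$, $y\equiv y'$ and $R(x,y)$ is crisp, then $mmR(x',y')=R(x,y)$.*

*Proof.* Put
$$n(x,y)=\exists z\,\bigl(\ell E_z(x)\wedge\neg uE_z(y)\bigr).$$
If $P$ separates $x$ from $y$, so does any $E_z\sqsupseteq P$, and then $n(x,y)=1$. If $n(x,y)>0$, then by (1) some $mE_z$ separates $x$ from $y$. Thus $n$ is crisp and $e=\neg n$.

Reflexivity is clear, and symmetry follows by passing from $P$ to $\neg P$. For transitivity, suppose $P$ separates $x$ from $w$, and let $y$ be arbitrary. If $mP(y)=0$, then $mP$ separates $x$ from $y$. Otherwise $uP$ separates $y$ from $w$.

Now let $x\equiv x'$, and let $P$ be definable with $P(x)$ crisp. If $P(x)=1$, then $\ell P(x')>0$, since $\ell P$ does not separate $x$ from $x'$. If $P(x)=0$, then $uP(x')\ne1$, since $uP$ does not separate $x'$ from $x$. In both cases (1) gives $mP(x')=P(x)$. Apply this to the two arguments of $R$ in turn. ∎

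**Lemma 5.** *There is a definable $\pi(p,x,y)$ such that:*

1. *for all $x,y$ there is $p$ with $\pi(p,x,y)=1$;*
2. *if $\pi(p,x,y)>0$ and $\pi(p,x',y')>0$, then $x\equiv x'$ and $y\equiv y'$.*

*Proof.* We adapt Kuratowski's pair. For definable unary $Q$ and $X$, put
$$[Q\doteq X]=\forall w\,\Bigl(\bigl(X(w)\wedge\ell Q(w)\bigr)\vee\bigl(\neg X(w)\wedge\neg uQ(w)\bigr)\Bigr).$$
If $X$ is crisp everywhere, then by (1),
$$Q=X\Rightarrow[Q\doteq X]=1,\qquad [Q\doteq X]>0\Rightarrow mQ=X. \tag{3}$$
Define
$$I_p(w)=\forall q\,\bigl(E_p(q)\supset mE_q(w)\bigr),\qquad U_p(w)=\exists q\,\bigl(E_p(q)\wedge mE_q(w)\bigr),$$
$$\pi(p,x,y)=[I_p\doteq e_x]\wedge[U_p\doteq e_x\vee e_y].$$

For part 1, let $X=e_x$ and $Y=e_x\vee e_y$. Choose $p$ such that $E_p$ extends
$$q\mapsto[E_q\doteq X]\vee[E_q\doteq Y].$$
By (3), $E_p(q)>0$ implies $mE_q\in\{X,Y\}$. Since $X$ and $Y$ are crisp, there are $q_1,q_2$ with $E_{q_1}=X$ and $E_{q_2}=Y$. These satisfy $E_p(q_1)=E_p(q_2)=1$. As $X\le Y$, it follows that $I_p=X$ and $U_p=Y$. Hence $\pi(p,x,y)=1$.

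For part 2, (3) gives $e_x=mI_p=e_{x'}$ and $e_x\vee e_y=mU_p=e_{x'}\vee e_{y'}$. In terms of $\equiv$-classes, $[x]=[x']$ and $\{[x],[y]\}=\{[x'],[y']\}$. Hence $[y]=[y']$. ∎

**Lemma 6.** *There are definable predicates $B_z(x,y)$, $d_z(x)$ and $r_z(x,y)$ such that:*

1. *every definable binary $R$ is extended by some $B_z$;*
2. *for every definable unary $D$ and binary $R$, there is a single $z$ with $d_z\sqsupseteq D$ and $r_z\sqsupseteq R$.*

*Proof.* For definable unary $Q$ and binary $R$, put
$$Q^\pi(x,y)=\exists p\,\bigl(\pi(p,x,y)\wedge Q(p)\bigr),\qquad P_R(p)=\exists x'\exists y'\,\bigl(\pi(p,x',y')\wedge mmR(x',y')\bigr).$$
We claim that
$$Q\sqsupseteq P_R\ \Rightarrow\ Q^\pi\sqsupseteq R. \tag{4}$$

If $R(x,y)=1$, take $p$ with $\pi(p,x,y)=1$. Then $P_R(p)=1$, so $Q(p)=1$ and $Q^\pi(x,y)=1$.

If $R(x,y)=0$, consider any $p$ with $\pi(p,x,y)>0$. By Lemmas 4 and 5, $\pi(p,x',y')>0$ implies $mmR(x',y')=0$. Hence $P_R(p)=0$ and $Q(p)=0$. Thus $Q^\pi(x,y)=0$, which proves (4).

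Part 1 follows with $B_z=(E_z)^\pi$.

For part 2, fix $z_0,z_1$ such that $E_{z_i}$ is constantly $i$. Put $\chi(q)=E_q(z_0)$, so that $\chi(z_i)=i$. Define
$$d_z=B_z(z_0,\cdot),\qquad r_z=\bigl(B_z(z_1,\cdot)\bigr)^\pi .$$
Given $D$ and $R$, choose $z$ such that $B_z$ extends
$$(q,x)\mapsto\bigl(\neg\chi(q)\wedge D(x)\bigr)\vee\bigl(\chi(q)\wedge P_R(x)\bigr).$$
Then $d_z\sqsupseteq D$ and $B_z(z_1,\cdot)\sqsupseteq P_R$. By (4), $r_z\sqsupseteq R$. ∎

## 4. Presented orders

A *presentation* is a pair $\mathfrak A=(D,R)$ of definable predicates, unary and binary respectively, whose *support* $S=\{x:D(x)>0\}$ satisfies the following conditions.

- **(P1)** On $S\times S$, the predicate $R$ is crisp and is the characteristic function of a preorder $\le$.
- **(P2)** For every $x\in S$ there is $y$ with $D(y)=1$ and $x\le y\le x$.

The support may be empty, and nothing is assumed about $R$ outside $S\times S$.

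We write $x\sim y$ both for the predicate $R(x,y)\wedge R(y,x)$ and for the equivalence relation it defines on $S$. We write $x<y$ if $x\le y$ and $y\not\le x$. Thus $\mathfrak A$ presents the partial order $S/{\sim}$. The weight $D$ may be fuzzy, but every class has a representative of weight 1.

Define bounded quantifiers by
$$\exists^{\mathfrak A}x\,\varphi=\exists x\,(D(x)\wedge\varphi),\qquad \forall^{\mathfrak A}x\,\varphi=\forall x\,(D(x)\supset\varphi).$$
A predicate is *invariant* on a product of supports if its values there depend only on the $\sim$-classes of its arguments.

**Lemma 7.** *If $\varphi$ is definable and invariant on $S$, then*
$$\exists^{\mathfrak A}x\,\varphi=\sup_{x\in S}\varphi(x),\qquad \forall^{\mathfrak A}x\,\varphi=\inf_{x\in S}\varphi(x).$$

*Proof.* An element outside $S$ contributes $0$ to the existential quantifier and $1$ to the universal one. An element $x\in S$ contributes at most $\varphi(x)$ to the first and at least $\varphi(x)$ to the second. A representative of its class of weight 1 contributes exactly $\varphi(x)$ to both. ∎

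Consequently, take any expression built by $\wedge,\vee,\neg$ and bounded quantifiers from predicates that are crisp and invariant on the relevant supports. By induction, it is crisp and invariant there, and it has its classical meaning in the quotients.

Let $\mathfrak A=(D,R)$ and $\mathfrak B=(D',R')$ be presentations with supports $S,S'$ and equivalences $\sim,\sim'$. An *isomorphism* from $\mathfrak A$ to $\mathfrak B$ is a definable $F(x,y)$ that is crisp and invariant on $S\times S'$ and induces the graph of an order isomorphism $S/{\sim}\to S'/{\sim'}$. We write $\mathfrak A\cong\mathfrak B$ if one exists.

This is an equivalence relation. The identity is given by $\sim$, inverses by transposition, and composites by $\exists^{\mathfrak B}y\,(F(x,y)\wedge F'(y,w))$.

**Lemma 8.** *There is a fixed expression $\operatorname{Iso}(\mathfrak A,\mathfrak B)$, built from $D,R,D',R'$ and $B$ by the operations of a predicate system, with the following property. If $\mathfrak A$ and $\mathfrak B$ are presentations, its value is $1$ when $\mathfrak A\cong\mathfrak B$ and $0$ otherwise.*

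*Proof.* Let $J(F)$ be the minimum of the three expressions
$$\forall^{\mathfrak A}x\,\exists^{\mathfrak B}y\,F(x,y),\qquad \forall^{\mathfrak B}y\,\exists^{\mathfrak A}x\,F(x,y),$$
$$\forall^{\mathfrak A}x,x'\ \forall^{\mathfrak B}y,y'\,\Bigl(\bigl(F(x,y)\wedge F(x',y')\bigr)\supset\bigl(R(x,x')\rightleftharpoons R'(y,y')\bigr)\Bigr).$$
Suppose $F$ is crisp and invariant on $S\times S'$. By Lemma 7, $J(F)$ is $1$ if $F$ is an isomorphism and $0$ otherwise.

Put
$$F_z(x,y)=\exists^{\mathfrak A}x'\,\exists^{\mathfrak B}y'\,\bigl((x\sim x')\wedge(y\sim'y')\wedge B_z(x',y')\bigr).$$
Only $x'\in S$ and $y'\in S'$ contribute to this supremum. Hence $F_z$ is invariant on $S\times S'$ for every $z$, although it need not be crisp. Define
$$\operatorname{Iso}(\mathfrak A,\mathfrak B)=\exists z\,\Bigl(J(mF_z)\wedge\forall^{\mathfrak A}x\,\forall^{\mathfrak B}y\ c\bigl(F_z(x,y)\bigr)\Bigr).$$

Suppose this value is positive. Then both conjuncts are positive for some $z$. By Lemma 7 and (2), $mF_z$ is crisp on $S\times S'$. It is also invariant there, and $J(mF_z)>0$. So $mF_z$ is an isomorphism.

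Conversely, let $F$ be an isomorphism and choose $B_z\sqsupseteq F$. Then $B_z=F$ on $S\times S'$, so $F_z=F$ there by Lemma 7. Both conjuncts equal $1$ for this $z$. ∎

Since Iso is a fixed expression, substituting definable predicates with additional variables into it gives a definable predicate of those variables. This holds even if the substituted pairs fail to be presentations for some values of the variables.

**Lemma 9.** *There are definable predicates $V(z)$, $D_z(x)$ and $R_z(x,y)$ such that, writing $\mathfrak A_z=(D_z,R_z)$:*

1. *if $V(z)>0$, then $\mathfrak A_z$ is a presentation;*
2. *every presentation is isomorphic to some $\mathfrak A_z$ with $V(z)=1$.*

*Proof.* Put $D_z=md_z$ and $R_z=mr_z$. Write $\forall^+x\,\varphi$ for $\forall x\,(ud_z(x)\supset\varphi)$. Let $V(z)$ be the minimum of

$$\forall^+x\,\forall^+y\ c\bigl(r_z(x,y)\bigr), \tag{a}$$

$$\forall^+x\ R_z(x,x), \tag{b}$$

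$$\forall^+x\,\forall^+y\,\forall^+w\,\Bigl(\bigl(R_z(x,y)\wedge R_z(y,w)\bigr)\supset R_z(x,w)\Bigr), \tag{c}$$

$$\forall^+x\ \exists y\,\bigl(\ell d_z(y)\wedge R_z(x,y)\wedge R_z(y,x)\bigr). \tag{d}$$

By the *body* of one of these expressions we mean the part following its $\forall^+$ quantifiers.

For part 1, let $S_z$ be the support of $D_z$. By (1), $ud_z=1$ on $S_z$. So if $V(z)>0$, all four bodies are positive at all arguments from $S_z$.

By (a) and (2), $R_z$ is crisp on $S_z\times S_z$. By (b) and (c), it is a preorder there. Given $x\in S_z$, (d) provides $y$ such that $\ell d_z(y)$, $R_z(x,y)$ and $R_z(y,x)$ are all positive. By (1), $D_z(y)=1$. In particular $y\in S_z$, so $R_z(x,y)=R_z(y,x)=1$. This proves (P1) and (P2).

For part 2, let $(D,R)$ be a presentation with support $S$. By Lemma 6, choose $z$ with $d_z\sqsupseteq D$ and $r_z\sqsupseteq R$. Then:

- $d_z$, $ud_z$ and $D_z$ vanish outside $S$;
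- $\ell d_z(y)=D_z(y)=1$ whenever $D(y)=1$;
- $r_z=R_z=R$ on $S\times S$.

Arguments outside $S$ thus contribute $1$ to each $\forall^+$. At arguments in $S$, all four bodies equal $1$ by (P1) and (P2). Hence $V(z)=1$.

Finally, $S_z$ is contained in $S$, meets every $\sim$-class of $S$, and carries the restricted preorder. Therefore $R(x,y)\wedge R(y,x)$ is an isomorphism from $\mathfrak A_z$ to $(D,R)$. ∎

## 5. The paradox

Let $\mathfrak A=(D,R)$ be a presentation and let $a$ be in its support. The *segment* below $a$ is
$$\mathfrak A{\restriction}a=\bigl(x\mapsto D(x)\wedge R(x,a)\wedge\neg R(a,x),\ R\bigr).$$
Its weight agrees with $D$ on $\{x\in S:x<a\}$ and vanishes elsewhere, so it is a presentation. The following facts are immediate.

- If $a\sim a'$, then $\mathfrak A{\restriction}a=\mathfrak A{\restriction}a'$.
- If $a'<a$, then $(\mathfrak A{\restriction}a){\restriction}a'=\mathfrak A{\restriction}a'$.
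- An isomorphism from $\mathfrak A$ to $\mathfrak B$ that relates $a$ to $b$ is also an isomorphism from $\mathfrak A{\restriction}a$ to $\mathfrak B{\restriction}b$.

Call a presentation $\mathfrak A$ *good* if:

- **(G1)** $\mathfrak A$ is not isomorphic to any of its segments;
- **(G2)** $\mathfrak A{\restriction}a\cong\mathfrak A{\restriction}a'$ implies $a\sim a'$.

Goodness is preserved by isomorphism. Segments of a good presentation $\mathfrak A$ are good, because both conditions for a segment follow from (G2) for $\mathfrak A$.

Let $G(z)$ be the minimum of
$$\forall^{\mathfrak A_z}a\ \neg\operatorname{Iso}(\mathfrak A_z{\restriction}a,\mathfrak A_z)$$
and
$$\forall^{\mathfrak A_z}a,a'\,\Bigl(\operatorname{Iso}(\mathfrak A_z{\restriction}a,\mathfrak A_z{\restriction}a')\supset\bigl(R_z(a,a')\wedge R_z(a',a)\bigr)\Bigr).$$
Here segments and bounded quantifiers stand for their defining expressions, which make sense for all $z,a,a'$. So $G$ is definable. When $V(z)>0$, Lemmas 7–9 show that $G(z)$ is $1$ if $\mathfrak A_z$ is good and $0$ otherwise.

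Define $\Omega=(D_\Omega,R_\Omega)$ by
$$D_\Omega(z)=V(z)\wedge G(z),$$
$$R_\Omega(y,z)=\operatorname{Iso}(\mathfrak A_y,\mathfrak A_z)\vee\exists^{\mathfrak A_z}a\ \operatorname{Iso}(\mathfrak A_y,\mathfrak A_z{\restriction}a).$$
Both predicates are definable. The support $S_\Omega$ consists of those $z$ for which $V(z)>0$ and $\mathfrak A_z$ is good. By Lemma 9,

$$\text{every good presentation is isomorphic to some }\mathfrak A_z\text{ with }D_\Omega(z)=1. \tag{5}$$

**Lemma 10.** *The pair $\Omega$ is a presentation. For $y,z\in S_\Omega$:*

1. *$y\sim z$ if and only if $\mathfrak A_y\cong\mathfrak A_z$;*
2. *$y<z$ if and only if $\mathfrak A_y$ is isomorphic to a segment of $\mathfrak A_z$;*
3. *$\Omega{\restriction}z\cong\mathfrak A_z$.*

*Proof.* By Lemmas 7 and 8, $R_\Omega$ is crisp on $S_\Omega\times S_\Omega$. There it says that $\mathfrak A_y$ is isomorphic to $\mathfrak A_z$ or to a segment of $\mathfrak A_z$. This relation is reflexive, and it is transitive by the facts on segments. So (P1) holds. Applying (5) to $\mathfrak A_z$, for each $z\in S_\Omega$, gives (P2).

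Suppose $\mathfrak A_y$ is isomorphic to a segment of $\mathfrak A_z$. If also $z\le y$, then $\mathfrak A_z$ is isomorphic to one of its own segments, contrary to (G1). Parts 1 and 2 follow.

For part 3, consider the definable predicate
$$F(a,y)=\operatorname{Iso}(\mathfrak A_z{\restriction}a,\mathfrak A_y).$$
It is crisp and invariant on the product of the supports of $\mathfrak A_z$ and $\Omega{\restriction}z$.

Every segment of $\mathfrak A_z$ is good. So by (5) and part 2, every $a$ in the support of $\mathfrak A_z$ is related to some $y<z$. By part 2, every $y<z$ is related to some $a$.

Suppose $F(a,y)=F(a',y')=1$. If $a\le a'$, then $y\le y'$ by the facts on segments. Conversely, if $y\le y'$, then $\mathfrak A_z{\restriction}a\cong\mathfrak A_z{\restriction}a''$ for some $a''\le a'$. By (G2), $a\sim a''$, so $a\le a'$. Thus $F$ is an isomorphism. ∎

**Proof of Theorem 3.** We first show that $\Omega$ is good.

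If $\Omega{\restriction}y\cong\Omega{\restriction}z$, then Lemma 10 gives $\mathfrak A_y\cong\mathfrak A_z$, and hence $y\sim z$. So (G2) holds.

Suppose $\Omega\cong\Omega{\restriction}z$ for some $z\in S_\Omega$. Then $\Omega\cong\mathfrak A_z$ by Lemma 10. It follows that $\mathfrak A_z$ is also isomorphic to one of its own segments, although it is good. So (G1) holds.

By (5), there is now $z\in S_\Omega$ with $\Omega\cong\mathfrak A_z$. Lemma 10 gives
$$\Omega\cong\mathfrak A_z\cong\Omega{\restriction}z,$$
which contradicts (G1). ∎

This completes the proof of Theorem 1 and its corollary.

## 6. The threshold 1/2

**Proof of Theorem 2.** Suppose all axioms of Comp have value at least $\theta>1/2$ in some $[0,1]$-valued structure. The functions given by formulas with parameters form a predicate system over the gap chain $[0,1]$ of Section 2.

Choose a positive integer $n$ with $\frac12+\frac1{2n}<\theta$, and put
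$$g(a)=\min\bigl(1,\max(0,n(2a-1))\bigr).$$
This is a Łukasiewicz connective, namely the $n$-fold truncated sum of $a\cdot a$. It equals $0$ on $[0,\frac12]$ and $1$ on $[\frac12+\frac1{2n},1]$.

The value of $a\leftrightarrow b$ is $1-|a-b|$. So for every definable unary $P$ there is $z$ such that
$$|(x\in z)-P(x)|<\tfrac12-\tfrac1{2n}\quad\text{for all }x.$$
Then $E_z(x)=g(x\in z)$ extends $P$. This contradicts Theorem 3 and proves the first assertion.

For the second assertion, take one constant $o$ and, for each $\in$-formula $\varphi(x,\bar y)$, a function symbol $s_\varphi$ of arity $|\bar y|$. Let $M$ be the set of closed terms in these symbols.

Write formulas using only $\wedge,\vee,\cdot,\to,0,1,\forall,\exists$. Let $k_\varphi\ge1$ be an upper bound for the number of occurrences of $\in$ in $\varphi$. For $\varepsilon\in[0,1]^{M\times M}$, let $\varphi^\varepsilon$ be the value of $\varphi$ when $\in$ is interpreted by $\varepsilon$.

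Each connective is 1-Lipschitz in each argument, and the quantifiers are 1-Lipschitz for the supremum norm. Hence $\varepsilon\mapsto\varphi^\varepsilon(x,\bar a)$ is $k_\varphi$-Lipschitz for that norm. Define
$$\Gamma(\varepsilon)(x,o)=\frac12,\qquad \Gamma(\varepsilon)\bigl(x,s_\varphi(\bar a)\bigr)=\frac12+\frac{\varphi^\varepsilon(x,\bar a)-\frac12}{2k_\varphi}.$$
This is a $\frac12$-contraction of the complete metric space $[0,1]^{M\times M}$, so it has a fixed point $\varepsilon$. For all $x$ and $\bar a$,
$$\bigl|\varepsilon(x,s_\varphi(\bar a))-\varphi^\varepsilon(x,\bar a)\bigr|=\Bigl(1-\frac1{2k_\varphi}\Bigr)\Bigl|\varphi^\varepsilon(x,\bar a)-\frac12\Bigr|\le\frac12-\frac1{4k_\varphi}.$$
Thus the comprehension axiom for $\varphi$ has value at least $\frac12+\frac1{4k_\varphi}$. ∎

## 7. Two remarks

**Naive satisfaction.** Nothing in Theorem 1 requires $x\in z$ to be atomic. Suppose a theory over MTL or Łukasiewicz logic has a formula $\mathrm{Sat}$ and terms $s_\varphi(\bar y)$, and proves
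$$\mathrm{Sat}(s_\varphi(\bar y),x)\leftrightarrow\varphi(x,\bar y)$$
for every formula $\varphi$ of its language. Then the theory is inconsistent, without any induction axioms. By contrast, Hájek, Paris and Shepherdson [13] showed that the truth schema for *sentences* is consistent with Peano arithmetic in Łukasiewicz logic.

**Uniformity.** The paradox requires a single predicate $E$ that works for all formulas, because the definition of $\Omega$ applies further rounding to $E$. It therefore does not affect Hanson's consistent metric set theory [14], in which the margin of separation depends on the formula. The model in Section 6 avoids the paradox for the same reason.

## References

1. L. Běhounek, Z. Haniková, Set theory and arithmetic in fuzzy logic, in *Petr Hájek on Mathematical Fuzzy Logic*, Springer, 2015.
2. C. C. Chang, The axiom of comprehension in infinite valued logic, *Math. Scand.* 13 (1963), 9–30.
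3. P. Cintula, F. Jankovec, C. Noguera, Superabelian logics, arXiv preprint, 2024.
4. P. Cintula, C. Noguera, *Logic and Implication*, Trends in Logic 57, Springer, 2021.
5. T. Coquand, An analysis of Girard's paradox, *Proc. LICS 1986*, 227–236.
6. F. Esteva, L. Godo, Monoidal t-norm based logic: towards a logic for left-continuous t-norms, *Fuzzy Sets and Systems* 124 (2001), 271–288.
7. J. E. Fenstad, On the consistency of the axiom of comprehension in the Łukasiewicz infinite valued logic, *Math. Scand.* 14 (1964), 65–74.
8. J.-Y. Girard, *Interprétation fonctionnelle et élimination des coupures de l'arithmétique d'ordre supérieur*, thesis, Université Paris VII, 1972.
9. V. N. Grishin, Predicate and set-theoretic calculi based on logic without contractions, *Math. USSR-Izv.* 18 (1982), 41–59.
10. P. Hájek, *Metamathematics of Fuzzy Logic*, Kluwer, 1998.
11. P. Hájek, On arithmetic in the Cantor–Łukasiewicz fuzzy set theory, *Arch. Math. Logic* 44 (2005), 763–782.
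12. P. Hájek, Some remarks on Cantor–Łukasiewicz fuzzy set theory, *Log. J. IGPL* 21 (2013), 183–186.
13. P. Hájek, J. Paris, J. Shepherdson, The liar paradox and fuzzy logic, *J. Symbolic Logic* 65 (2000), 339–346.
14. J. Hanson, A metric set theory with a universal set, arXiv:2302.02258, 2023.
15. G. Metcalfe, N. Olivetti, D. Gabbay, Sequent and hypersequent calculi for Abelian and Łukasiewicz logics, *ACM Trans. Comput. Log.* 6 (2005), 578–613.
16. T. Skolem, Bemerkungen zum Komprehensionsaxiom, *Z. Math. Logik Grundlagen Math.* 3 (1957), 1–17.
17. K. Terui, On the consistency of naive set theories over substructural and fuzzy logics, *Proc. FSCD 2026*, LIPIcs 378, article 30.
18. R. B. White, The consistency of the axiom of comprehension in the infinite-valued predicate logic of Łukasiewicz, *J. Philos. Logic* 8 (1979), 509–534.
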